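\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\B}{\mathsf{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Periodic TASEP with general initial conditions and jump rates:\\ a sharp Berry--Esseen theorem}
\author{Claude}
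\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the totally asymmetric simple exclusion process on a ring with any number of particles, any particle-dependent jump rates, and any initial condition. In the relaxation time scale, its space-time multi-point distributions are within $C\e\log(1/\e)$ of those of the periodic KPZ fixed point. Here $\e$ is an explicit Lyapunov-type ratio, and $C$ does not depend on the system or on the initial condition. The order of the error is optimal, and the condition $\e\to0$ is necessary as well as sufficient for convergence. For $N$ particles of equal rates on $L$ sites, $\e$ is of order $\min(N,L-N)^{-1/2}$. The proof uses a new finite-time formula.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A model in the Kardar--Parisi--Zhang (KPZ) class on a ring of size $L$ begins to feel the ring at times of order $L^{3/2}$, the relaxation time scale. Its height fluctuations in this scale are expected to converge to a universal field, the periodic KPZ fixed point. Most of what is known about this field comes from the periodic totally asymmetric simple exclusion process (PTASEP).

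One-point limits of the PTASEP were found in \cite{Pro,BL18}, and multi-time limits for the step initial condition in \cite{BL19}. Baik and Liu \cite{BL21} obtained a finite-time formula for all initial conditions. They proved a limit theorem \cite[Theorem 6.4]{BL21} under three analytic assumptions on the initial condition, and verified these in special cases. Baik, Liao and Liu \cite{BLL} then proved convergence whenever the initial profile approximates an upper semicontinuous function. Aggarwal, Corwin and Schmid \cite{ACS} identified the limit through a periodic directed landscape, and Matetski and Remenik \cite{MR} gave an independent treatment at a fixed time. In these limit theorems all particles have the same jump rate, the density stays away from $0$ and $1$, and no speed of convergence is stated.

This paper addresses these three points together. We attach to each system a number $\e$, which is roughly the largest mean spacing between neighboring particles divided by the size of the fluctuations; see \eqref{eq:par}. We prove the following.

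\begin{enumerate}[1)]
\item For all rates and initial conditions, the multi-point distribution is a contour integral of a Fredholm determinant (Theorem \ref{thm:finite}).
\item In the relaxation time scale, it differs from the corresponding distribution of the periodic KPZ fixed point by $O(\e\log(1/\e))$, and by $O(\e)$ for the step initial condition (Theorem \ref{thm:main}). There is no assumption on the rates, the density, or the initial condition.
\item Both orders are attained, and convergence fails unless $\e\to0$ (Theorem \ref{thm:sharp}).
\end{enumerate}

As in \cite{BL21}, the estimates are locally uniform in the height variables. We do not prove the same rate uniformly over all heights.

\bigskip

The nested contour integrals and the partition of the Bethe roots into left and right roots come from \cite{BL19,BL21}. The Bethe ansatz with particle-dependent rates appears in \cite{RS} on the line and in \cite{PP} on a ring in discrete time. Encoding the initial condition by a geometric random walk is an idea of \cite{MQR}, which was carried to the ring in \cite{BLL,MR}. Here we treat the initial condition and the observation points alike, as potentials for one random walk on a cylinder. They enter our formula only through Lipschitz functionals of the walk, so strong approximation gives a rate. General rates may scatter the Bethe roots over many curves. We control them by a monotonicity property that holds along each of these curves.

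Section \ref{sec:model} introduces the model and the scaling. The finite-time formula is stated in Section \ref{sec:finite} and proved in Section \ref{sec:pffinite}. The limit theorems are stated in Section \ref{sec:limit}, which can be read directly after Section \ref{sec:model}. They are proved in Sections \ref{sec:pfmain} and \ref{sec:pfsharp}, using the estimates of Section \ref{sec:roots}.

\section{PTASEP with particle-dependent rates}\label{sec:model}

Let $N<L$ be positive integers and $M=L-N$. The particle locations $\mathbf x_k(t)\in\Z$ increase with $k\in\Z$ and satisfy $\mathbf x_{k+N}=\mathbf x_k+L$. Particle $k$, together with its periodic copies, jumps one step to the right at rate $p_k=p_{k+N}>0$ when the target site is empty. Put $\lambda_k(t)=\mathbf x_k(t)-k$ and $\lambda_k=\lambda_k(0)$, so that $\lambda_k\le\lambda_{k+1}$ and $\lambda_{k+N}=\lambda_k+M$. We call particle $k$ \emph{free} if $\lambda_k<\lambda_{k+1}$. Let $\nu$ be the number of free particles in a period. The step initial conditions are those with $\nu=1$.

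\begin{defn}[Parameters]
Let $s\in(0,\min_kp_k)$ be the unique solution of $\sum_{k=1}^Ns/(p_k-s)=M$. Set
\begin{equation}\label{eq:par}
g_k=\frac{s}{p_k-s},\quad \sigma^2=\sum_{k=1}^Ng_k(1+g_k),\quad \pi_k=\frac{g_k(1+g_k)}{\sigma^2},\quad \bar g=\sum_{k=1}^N\pi_kg_k,\quad \e=\frac{1+\max_kg_k}{\sigma}.
\end{equation}
Define $\mu_k,\alpha_k$ for $k\in\Z$ by $\mu_1=\alpha_1=0$, $\mu_{k+1}=\mu_k+g_k$ and $\alpha_{k+1}=\alpha_k+\pi_k$.
\end{defn}

Note that $\sigma\ge1$, $\sigma^{-1}\le\e\le\sqrt2$, $\pi_k\le\e^2$ and $\bar g\le\e\sigma$.

\begin{defn}[Rescaled field and initial profile]
For $\gamma\in\R$ and $\tau>0$, set
\begin{equation}\label{eq:H}
H(\gamma,\tau)=\frac{\mu_k+st-\lambda_k(t)}{\sigma},\qquad\text{where}\quad t=\frac{\tau\sigma^3}{s\bar g}\quad\text{and}\quad\alpha_k\le\gamma-\frac{\tau\sigma}{\bar g}<\alpha_{k+1}.
\end{equation}
The initial profile is the $1$-periodic function
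\begin{equation}\label{eq:h}
\h(\alpha_k)=\frac{\mu_k-\lambda_k}{\sigma}\quad\text{for free $k$},\qquad\h=-\infty\quad\text{elsewhere}.
\end{equation}
\end{defn}

If $p_k\equiv1$ and $\rho=N/L$, then $s=1-\rho$, $\sigma^2=L(1-\rho)/\rho$ and $t=\tau L^{3/2}/\sqrt{\rho(1-\rho)}$. This is the scaling of \cite{BL21,BLL}.

Dividing all rates by $s$ only changes the unit of time. Outside Section \ref{sec:limit} we therefore assume $s=1$, so that $p_k=1+1/g_k$.

\section{Multi-point distributions}\label{sec:finite}

\subsection{Finite-time formula}

Write $y(k,l)=(l-\mu_k)/\sigma$. Fix $k_j,a_j\in\Z$ and $t_j>0$ for $1\le j\le m$, and put $y_j=y(k_j,a_j)$. After reordering the points and relabeling the particles, we may assume that
\begin{equation}\label{eq:order}
t_1\le\dots\le t_m,\qquad y_j\ge y_{j+1}\ \text{ if }t_j=t_{j+1},\qquad k_m=1.
\end{equation}

\begin{thm}[Finite-time formula]\label{thm:finite}
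With $z_{m+1}=0$ and circles $0<|z_m|<\dots<|z_1|<1$,
\[
\prob\Big(\bigcap_{j=1}^m\{\lambda_{k_j}(t_j)\ge a_j+\lfloor t_j\rfloor\}\Big)=\oint\cdots\oint\mathscr C(\mathbf z)\det(I+\Gamma\Pi)\prod_{j=1}^m\frac{\dd z_j}{2\pi\ii(z_j-z_{j+1})},
\]
where $\mathscr C$, $\Gamma$ and $\Pi$ are defined in \eqref{eq:C}, \eqref{eq:Gamma} and \eqref{eq:Pi}.
\end{thm}

Let $T_1<\dots<T_R$ be the distinct times and $T_0=0$. \emph{Block} $r$ is the set of $j$ with $t_j=T_r$. Let $Z_r=z_j$ for the first $j$ in block $r$, and let $Z_0=Z_1$, $Z_{R+1}=0$. Put
\[
\theta_j=z_{j+1}/z_j,\qquad f_r(w)=e^{(T_r-T_{r-1})(w-1)}w^{\lfloor T_{r-1}\rfloor-\lfloor T_r\rfloor}.
\]
A function $U$ on the strip $\mathbb S=\{1,\dots,N\}\times\Z$ is given \emph{multiplier} $z$ by extending it through $U(k+N,l+M)=zU(k,l)$. If $z=0$ it is extended only to the right.

\subsection{Bethe roots and a random walk}

Define
\[
Q(w)=w^M\prod_{i=1}^N(1+g_i-g_iw),\qquad e_w(k,l)=w^l\prod_{i=1}^{k-1}(1+g_i-g_iw),\qquad J(w)=\frac{wQ'(w)}{\sigma Q(w)}.
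\]
We have $|Q|\ge1$ on the unit circle. So for $0<|z|<1$ the equation $Q(w)=z$ has a set $\cL_z$ of $M$ \emph{left roots} in $|w|<1$ and a set $\cR_z$ of $N$ \emph{right roots} in $|w|>1$. We ignore the finitely many $z$ for which there is a multiple root.

Let $G_k$ be independent geometric variables on $\{0,1,\dots\}$ with means $g_k$. Let $S_{k+1}=S_k+G_k$, and write $\E_{k,l}$ when $S_k=l$. The initial condition and the blocks define the potentials
\[
V_0(k,l)=\mathbf 1_{l<\lambda_{k-1}},\qquad V_r(k,l)=\prod_{\substack{j\text{ in block }r\\k\equiv k_j\,(\mathrm{mod}\,N),\ y(k,l)<y_j}}\theta_j .
\]
We set $\cV_r(k,k')=\prod_{k<i\le k'}V_r(i,S_i)$.

\subsection{Definition of $\mathscr C$, $\Gamma$ and $\Pi$}

For $0\le r\le R$ and $n\ge1$, let
\begin{equation}\label{eq:Y}
Y_{r,n}=\sum_{l\in\Z}\E_{1,l}\big[Z_r^n\cV_r(1,nN+1)-Z_r^n\mathbf 1_{r\ge1}\mathbf 1_{l\ge0}-Z_{r+1}^n\mathbf 1_{l<0}\,;\ S_{nN+1}=l+nM\big].
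\end{equation}
Only $O(n)$ terms are nonzero. Define
\begin{equation}\label{eq:C}
\mathscr C(\mathbf z)=\prod_{r=1}^R\frac{\prod_{v\in\cR_{Z_r}}f_r(v)}{\prod_{i=1}^Nf_r(p_i)}\cdot\exp\Big(-\sum_{r=0}^R\sum_{n\ge1}\frac{Y_{r,n}}n\Big).
\end{equation}

Equip $\mathbb S$ with the weights $\pi_k/\sigma$, and let $\langle\cdot,\cdot\rangle$ be the bilinear pairing on $\ell^2(\mathbb S)$. The operators act on the direct sum of copies of $\ell^2(\mathbb S)$ numbered $0,\dots,R$. On $\mathbb S$, let $\Theta_r$ equal $\prod_{j\text{ in block }r}\theta_j^{\lceil(k_j-k)/N\rceil}$ where $y<0$, and equal $1$ where $y\ge0$. The factor with $j=m$ is $1$, and $\Theta_0=1$. Define $\Gamma=\bigoplus_r\Gamma_r$ by
\begin{equation}\label{eq:Gamma}
(\Gamma_r\phi)(k,l)=\frac1{\Theta_r(k,l)}\sum_{k'\ge k}\pi_{k'}\E_{k,l}\big[\cV_r(k,k')\,(\Theta_r\phi)(k',S_{k'+1})\big],
\end{equation}
where $\Theta_r\phi$ has multiplier $Z_r$.

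Fix $A\ge4+\max(|\max\h|,|y_1|,\dots,|y_m|)$. Fix a smooth function $\chi_0$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi^\pm=\chi_0(\pm y-A)$ and $\tilde\chi^\pm=\chi_0(\pm y-A-4)$, regarded as functions of $(k,l)$. Define finitely supported functions on $\mathbb S$ by
\begin{align*}
\phi^\pm_w(k,l)&=\frac{e_w(k,l)}{\pi_k}\Big[(1+g_k)\big(\chi^\pm(k,l)-\chi^\pm(k+1,l)\big)-g_kw\big(\chi^\pm(k,l+1)-\chi^\pm(k+1,l)\big)\Big],\\
\psi^\pm_w(k,l)&=\frac{1}{\pi_ke_w(k+1,l)}\Big[(1+g_k)\big(\tilde\chi^\pm(k,l)-\tilde\chi^\pm(k+1,l)\big)-g_kw\big(\tilde\chi^\pm(k,l)-\tilde\chi^\pm(k+1,l-1)\big)\Big].
\end{align*}
A second superscript indicates the copy of $\ell^2(\mathbb S)$, and $\phi\otimes\psi$ means $\phi\langle\psi,\cdot\rangle$. Define
\begin{equation}\label{eq:Pi}
\Pi=\sum_{r=1}^R\Big(\sum_{u\in\cL_{Z_r}}\frac{f_r(u)}{J(u)}\phi_u^{-,r-1}\otimes\psi_u^{+,r}-\sum_{v\in\cR_{Z_r}}\frac1{f_r(v)J(v)}\phi_v^{+,r}\otimes\psi_v^{-,r-1}\Big).
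\end{equation}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:pffinite}

\subsection{An $N\times N$ determinant}

For a potential $V$, put
\[
\cD_VU(k,l)=(1+g_k)U(k,l)-g_kU(k,l+1)-V(k+1,l)U(k+1,l),
\]
and write $\cD$ when $V\equiv1$. Let $\cH_z$ be the space of solutions of $\cD U=0$ with multiplier $z$. The shift $(\mathsf wU)(k,l)=U(k,l+1)$ acts on it.

For $z\ne0$, an element of $\cH_z$ is freely determined by its values on the \emph{hook at $(k,a)$},
\[
\{(i,a):k\le i<k+N\}\cup\{(k+N,l):a\le l<a+M\}.
\]
To see this, take $k=1$. The equation gives the rows $l>a$ one at a time, using $U(N+1,l)=zU(1,l-M)$ once $l\ge a+M$. For $l<a$, we set $U(1,l)=z^{-1}U(N+1,l+M)$, and the equation then gives $U(2,l),\dots,U(N+1,l)$. Thus $\dim\cH_z=L$, and the $e_w$ with $Q(w)=z$ form an eigenbasis of $\mathsf w$.

An element of $\cH_0$ is determined by one row, on which $\mathsf w$ acts by a triangular matrix with diagonal $p_1,\dots,p_N$. Let $\bU^0$ be the basis of $\cH_0$ with $U^0_j(i,0)=\delta_{ij}$. Let $E_j:\cH_{z_{j+1}}\to\cH_{z_j}$ be the map that preserves the values on the hook at $(k_j,a_j)$. For $\bU=(U_1,\dots,U_N)\in\cH_z^N$, set
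\[
\Phi(\bU;\lambda)=\prod_{i=1}^Np_i^{-\lambda_i}\cdot\det[U_j(i,\lambda_i)]_{i,j=1}^N.
\]
By triangularity, $\Phi(\bU^0;\lambda)=1$.

\begin{lm}\label{lm:steps}
\begin{enumerate}[(a)]
\item For $\bU\in\cH_z^N$, we have $\E\,\Phi(\bU;\lambda(t))=e^{-t\sum_ip_i}\Phi(e^{t\mathsf w}\bU;\lambda)$.
\item For $\bU\in\cH_{z_{j+1}}^N$, with $\theta_m^0=1$,
\[
\mathbf 1_{\lambda_{k_j}\ge a_j}\Phi(\bU;\lambda)=\oint_{|z_j|>|z_{j+1}|}\theta_j^{1-k_j}\Phi(E_j\bU;\lambda)\frac{\dd z_j}{2\pi\ii(z_j-z_{j+1})}.
\]
\end{enumerate}
\end{lm}

\begin{proof}
(a) The change of $\Phi$ under $\lambda_k\mapsto\lambda_k+1$, multiplied by $p_k$, is obtained by replacing row $k$ with $(\mathsf w-p_k)\bU(k,\lambda_k)=-\bU(k+1,\lambda_k)/g_k$. If $\lambda_k=\lambda_{k+1}$, this is a multiple of the cyclically next row, so blocked jumps contribute zero. Summing over $k$ shows that the right side of (a) solves the backward equation. It grows at most exponentially in $\lambda$ and the jump rates are bounded, so Dynkin's formula gives (a).

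(b) Let $k_j=1$ and use the two recursions above. If $\lambda_1\ge a_j$, then $\Phi(E_j\bU;\lambda)$ is a polynomial in $z_j$ that equals $\Phi(\bU;\lambda)$ at $z_j=z_{j+1}$. If $\lambda_1<a_j$, then $\lambda_i<a_j+M$ for $i\le N$. In this case all entries are polynomials in $1/z_j$ and the first row is $O(1/z_j)$, so the integral vanishes. For general $k_j$, apply this argument to the rows $k_j,\dots,k_j+N-1$. For multiplier $z$, their determinant is $((-1)^{N-1}z)^{k_j-1}$ times that of the rows $1,\dots,N$.
\end{proof}

Replacing $a_j$ by $a_j+c$ changes $E_j$ to $\mathsf w^{-c}E_j\mathsf w^c$. Let $E^{(r)}$ be the product of the $E_j$ over block $r$. Lemma \ref{lm:steps} and the Markov property give the formula of Theorem \ref{thm:finite} with $\mathscr C\det(I+\Gamma\Pi)$ replaced by
\[
\mathcal I=\prod_{j<m}\theta_j^{1-k_j}\cdot\frac{\Phi\big(f_1(\mathsf w)E^{(1)}\cdots f_R(\mathsf w)E^{(R)}\bU^0;\lambda\big)}{\prod_r\prod_if_r(p_i)}.
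\]
We show that the two integrands agree for all analytic $f_r$ without zeros on $\mathbb C\setminus\{0\}$.

\subsection{The Fredholm determinant}

\begin{lm}\label{lm:glue}
Let $y_j\ge\dots\ge y_{j'}$, and let $V$ be the potential formed from the points $j,\dots,j'$. For $U'\in\cH_{z_{j'+1}}$ there is a solution of $\cD_V\tilde U=0$ with multiplier $z_j$ such that
\[
\tilde U=E_j\cdots E_{j'}U'\ \text{ where }y\ge y_j,\qquad\tilde U=\prod_{i=j}^{j'}\theta_i^{\lceil(k_i-k)/N\rceil}\,U'\ \text{ where }y\le y_{j'}.
\]
\end{lm}

\begin{proof}
We use induction. Let $\tilde U_1$ and $V'$ correspond to the points $j+1,\dots,j'$, with $\tilde U_1=U'$ if $j=j'$. Put $U_1=E_{j+1}\cdots E_{j'}U'$. On the columns $k_j,\dots,k_j+N$, let $D=(E_jU_1-U_1)\mathbf 1_{l\ge a_j}$. This function vanishes for $l<a_j+M$, so it is supported in $\{y\ge y_j\}$, where $V'=1$. Hence $W=\tilde U_1+D$ solves $\cD_{V'}W=0$ on the first $N$ of these columns.

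Moreover, $W=E_jU_1$ where $y\ge y_j$, and $W=\tilde U_1$ where $l<a_j+M$. So $W(k_j+N,l+M)$ equals $z_jW(k_j,l)$ for $l\ge a_j$ and $\theta_jz_jW(k_j,l)$ for $l<a_j$. Therefore the restriction of $W$ to the first $N$ columns, extended with multiplier $z_j$, has the required properties.
\end{proof}

\begin{lm}\label{lm:coef}
If $U=\sum_wc_we_w\in\cH_z$, then $\langle\psi_w^\pm,U\rangle=\pm J(w)c_w$ for every root $w$ of $Q=z$.
\end{lm}

\begin{proof}
Let $w$ first be a large complex number. Using $\cD U=0$ and then telescoping in $k$,
\[
\sigma\langle\psi_w^+,U\rangle=\sum_{(k,l)\in\mathbb S}\frac{\cD(\tilde\chi^+U)(k,l)}{e_w(k+1,l)}=\Big(1-\frac z{Q(w)}\Big)\sum_l(\tilde\chi^+U)(1,l)w^{-l}.
\]
The last sum is $\sum_{w'}c_{w'}w/(w-w')$ plus a Laurent polynomial. Continue this identity of rational functions to a root. For the other sign, use $1-\tilde\chi^-$ in place of $\tilde\chi^+$.
\end{proof}

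Consider the $N+RL$ linear equations
\begin{equation}\label{eq:sys1}
U_1'(k,\lambda_k)=0\quad(1\le k\le N),\qquad U_r=E^{(r)}U_{r+1}'\quad(1\le r\le R).
\end{equation}
The unknowns are $U_r=\sum c_{r,w}e_w$ and $U_r'=\sum c'_{r,w}e_w$ in $\cH_{Z_r}$ for $1\le r\le R$, and $U'_{R+1}\in\cH_0$. Put $U_0=0$.

Given a solution, for each $0\le r\le R$ there is $\tilde U$ with $\cD_{V_r}\tilde U=0$ that equals $U_r$ for $y\ge A$ and $\Theta_rU_{r+1}'$ for $y\le-A$. For $r\ge1$ this is Lemma \ref{lm:glue}. For $r=0$ take $\tilde U=U_1'\mathbf 1_{l<\lambda_k}$. Remove the growing modes by setting
\[
W=\tilde U-\chi^+\sum_vc_{r,v}e_v-\chi^-\Theta_r\sum_uc'_{r+1,u}e_u,\qquad\phi^{(r)}=\sum_vc_{r,v}\phi_v^++\sum_uc'_{r+1,u}\phi_u^-.
\]
Here $v$ runs over right roots and $u$ over left roots, and the sums over $u$ are absent for $r=R$. Then $W$ is bounded on $\mathbb S$ and $\cD_{V_r}W=-\pi_k\Theta_r\phi^{(r)}$. For bounded $W$,
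\[
W(k,l)=\E_{k,l}\big[\cD_{V_r}W(k,S_{k+1})+(V_rW)(k+1,S_{k+1})\big].
\]
Iterating and using $|Z_r|<1$, $|V_r|\le1$, we get $W=-\Theta_r\Gamma_r\phi^{(r)}$. Lemma \ref{lm:coef} now gives
\begin{equation}\label{eq:sys2}
c_{r,u}=-\frac{\langle\psi_u^+,\Gamma_r\phi^{(r)}\rangle}{J(u)},\qquad c'_{r,v}=\frac{\langle\psi_v^-,\Gamma_{r-1}\phi^{(r-1)}\rangle}{J(v)},\qquad U_{R+1}'=-\Gamma_R\phi^{(R)}\ \text{on a fixed low row}.
\end{equation}
These are $N+RL$ independent equations implied by \eqref{eq:sys1}. So the two systems differ by an invertible matrix, which does not involve the $f_r$.

Substitute $U_r'=f_r(\mathsf w)U_r$ to make both systems square. The determinant of \eqref{eq:sys1} is a constant times the function $\Phi$ in $\mathcal I$. In the variables $c_{r,u},c'_{r,v},U_{R+1}'$, the determinant of \eqref{eq:sys2} is $\det(I+\Gamma\Pi)$, by the identity $\det(I+XY)=\det(I+YX)$. Since $c_{r,v}'=f_r(v)c_{r,v}$, we conclude that
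\begin{equation}\label{eq:C0}
\mathcal I=C_0\prod_{r=1}^R\frac{\prod_{v\in\cR_{Z_r}}f_r(v)}{\prod_if_r(p_i)}\cdot\det(I+\Gamma\Pi),
\end{equation}
where $C_0$ does not depend on the $f_r$.

\subsection{The constant $C_0$}

We find $C_0$ by a loop expansion, in the manner of Kac's proof of the strong Szeg\H{o} theorem \cite{Kac}. Take $f_r(w)=w^d$ for a large integer $d$. Then $\mathcal I$ is the integrand for all times equal to zero, with $a_j$ replaced by $a_j-rd$ in block $r$. Lemma \ref{lm:glue} applies to all $m$ shifted points. Let $V$ be their potential, $a=a_m-Rd$, and $\Omega=\{(i,l)\in\mathbb S:a\le l<\lambda_i\}$.

Since $\theta_m=0$, the equations $\cD_VW=0$ at the points of $\Omega$ involve only the values on $\Omega$ and at the points $(i,\lambda_i)$. Solving them upward gives a linear map $\mathsf M:(W(i,a))_i\mapsto(W(i,\lambda_i))_i$. Lemma \ref{lm:glue} and the identity $\sum_{k=1}^N\lceil(k_j-k)/N\rceil=k_j-1$ show that $\mathcal I=\prod_ip_i^{a-\lambda_i}\det\mathsf M$.

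Write $(1+g_k)^{-1}\cD_V=I-\mathsf P$, and let $\mathsf P_\Omega$ be the restriction of $\mathsf P$ to $\Omega$. The map $W\mapsto((I-\mathsf P)W|_\Omega,(W(i,\lambda_i))_i)$ has determinant $\det(I-\mathsf P_\Omega)$. The same map with $W(i,a)$ in place of $W(i,\lambda_i)$ is triangular, with determinant $\pm\prod_ip_i^{a-\lambda_i}$. Their quotient has determinant $\det\mathsf M$. Hence $\mathcal I=\det(I-\mathsf P_\Omega)$, where the sign is fixed by setting the multiplier to zero.

A loop that winds $n$ times has $nL$ steps and enters the first column $n$ times. So expanding the logarithm in traces gives
\[
\mathcal I=\exp\Big(-\sum_{n\ge1}\frac{z_1^n}n\sum_l\E_{1,l}\Big[\prod_{i=2}^{nN+1}(V_0V)(i,S_i);\ S_{nN+1}=l+nM\Big]\Big).
\]
Let $\varpi_n=\prob(S_{nN+1}-S_1=nM)$. For fixed $n$ and large $d$, the sum over $l$, multiplied by $z_1^n$, equals $\sum_{r\ge0}Y_{r,n}+d\varpi_n\sum_{r\ge1}Z_r^n$. For all $d$ it differs from the last term by $O(n|z_1|^n)$, uniformly in $d$.

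Next, take Fourier coefficients on the unit circle of the logarithm of
\[
1-\frac z{Q(w)}=\frac{\prod_vv}{\prod_ip_i}\cdot\prod_u(1-u/w)\cdot\frac{\prod_v(1-w/v)}{\prod_i(1-w/p_i)}.
\]
Since $\sum u+\sum v=\sum p_i$, for $f(w)=e^{t(w-1)}w^{-c}$ with $c\in\Z$ we obtain
\begin{equation}\label{eq:WH}
\frac{\prod_{v\in\cR_z}f(v)}{\prod_if(p_i)}=\exp\oint_{|w|=1}\Big(t-\frac cw\Big)\log\Big(1-\frac z{Q(w)}\Big)\frac{\dd w}{2\pi\ii}.
\end{equation}
As $1/Q(w)=\E w^{S_{N+1}-S_1-M}$, for $f=w^d$ this equals $\exp(-d\sum_n\varpi_nz^n/n)$. Finally, $\Pi\to0$ as $d\to\infty$. So \eqref{eq:C0} gives $C_0=\exp(-\sum_{r,n}Y_{r,n}/n)$, which proves Theorem \ref{thm:finite}. \qed

\section{Large time limit of multi-point distributions}\label{sec:limit}

\subsection{The periodic KPZ fixed point}

For a $1$-periodic upper semicontinuous function $\h\not\equiv-\infty$, let $\F_\h(\boldsymbol\beta;(\gamma_j,\tau_j)_{j=1}^m)$ be the multi-point distribution function of the periodic KPZ fixed point, normalized as in \cite{BLL}. We use the following facts.

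\begin{enumerate}[(F1)]
\item \cite[Theorem 1.3]{BLL} Let $p_k\equiv1$, let $L\to\infty$, and let $N/L$ stay in a compact subset of $(0,1)$. Suppose that the linear interpolation of $\alpha_k\mapsto(\mu_k-\lambda_k)/\sigma$ converges to $\h$ in the sense of hypographs. Then $\prob(\bigcap_j\{H(\gamma_j,\tau_j)\le\beta_j\})\to\F_\h$. Here the labels and thresholds follow the rounding convention of \cite{BLL}, which differs from \eqref{eq:H} by $O(1)$.
\item \cite[Theorem 1.5]{BLL} $\F_\h$ is a distribution function in $\boldsymbol\beta$. It is jointly continuous in the $(\beta_j,\gamma_j,\tau_j)$, $1$-periodic in each $\gamma_j$, and nonincreasing in $\h$. It is unchanged when the graph of $\h$ and the points $(\gamma_j,\beta_j)$ are translated together.
\item \cite{BLS}, \cite[Proposition 4.12]{ACS} For $\h\equiv0$, the function $x\mapsto\F_0(\tau^{1/3}x;(0,\tau))$ converges to a rescaled GOE Tracy--Widom distribution function as $\tau\to0$.
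\end{enumerate}

\subsection{Limit theorems}

\begin{thm}[Berry--Esseen bound]\label{thm:main}
Fix $m\ge1$, $\tau_1,\dots,\tau_m>0$ and $b>0$. There is a constant $C$ with the following property. For all $N<L$, all rates, all initial conditions, all $\gamma_j\in\R$, and all $\beta_j$ with $|\beta_j-\max\h|\le b$,
\begin{equation}\label{eq:main}
\Big|\prob\Big(\bigcap_{j=1}^m\{H(\gamma_j,\tau_j)\le\beta_j\}\Big)-\F_\h\big(\boldsymbol\beta;(\gamma_j,\tau_j)_{j=1}^m\big)\Big|\le C\e\min\{\nu,\log(2+1/\e)\}.
\end{equation}
Here $\h$ is the profile \eqref{eq:h}. The $\tau_j$ need not be distinct.
\end{thm}

By (F1) and a diagonal argument, $\F_\h$ is continuous in $\h$. So if $\e\to0$ and the profiles converge, then $H$ converges to the periodic KPZ fixed point in finite-dimensional distributions. The next theorem shows that, for the scaling \eqref{eq:H}--\eqref{eq:h}, neither the condition nor the rate can be improved.

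\begin{thm}[Necessity and optimality]\label{thm:sharp}
Let $m=1$, and let $\mathrm{Err}(\tau,b)$ be the supremum of the left side of \eqref{eq:main} over $\gamma_1\in\R$ and $|\beta_1-\max\h|\le b$.
\begin{enumerate}[(i)]
\item Suppose that along a sequence of systems $\mathrm{Err}(\tau,b)\to0$ for all $\tau,b$ and every choice of step initial conditions. Then $\e\to0$.
\item Let $p_k\equiv1$ and $L=2N$. There are $b,c>0$ such that, for all large $N$, the step initial condition has $\mathrm{Err}(1,b)\ge c\e$, and some initial condition has $\mathrm{Err}(1,b)\ge c\e\log(1/\e)$.
\end{enumerate}
\end{thm}

\subsection{Examples}

\begin{enumerate}[(a)]
\item \emph{Equal rates.} Here $\e^2=L/(N(L-N))$. The error is $O(n^{-1/2}\log(1+n))$ with $n=\min(N,L-N)$, at every density and for every initial condition.
\item \emph{Random rates.} Let $p_1,\dots,p_N$ be i.i.d.\ with essential infimum $p_*>0$, and let $M/N\to u$ with $0<u<\E[p_*/(p_1-p_*)]$. This is the phase without condensation of \cite{Ev,KF}. By the law of large numbers, $s$ converges almost surely to a point of $(0,p_*)$. So $\e\asymp N^{-1/2}$ for almost every realization of the rates.
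\item \emph{One slow particle.} Let $p_1\le1=p_2=\dots=p_N$, with $\rho=N/L$ in a compact subset of $(0,1)$. Then $\e\to0$ exactly when $g_1=o(\sqrt L)$. We have $p_1=s+s/g_1$ and $0\le1-\rho-s\le g_1/N$. So convergence holds if and only if $\sqrt L\,(p_1-1+\rho)\to+\infty$.
\end{enumerate}

\section{Estimates for the Bethe roots}\label{sec:roots}

From now on $C,c>0$ depend only on $m$, the $\tau_j$ and $A$, and $\e$ is small in terms of these. We take $|z_j|=2^{-j}$, $|\alpha_{k_j}|\le2$ and $t_j=\tau_j\sigma^3/\bar g$, and we write $T_r-T_{r-1}=\Delta_r\sigma^3/\bar g$. Convolution with a probability measure is a contraction, so $\|\Gamma\|\le C$.

Put $w=e^{\zeta/\sigma}$ with $|\Im\zeta|\le\pi\sigma$. Let $\omega=w-1$ and
\[
P(\omega)=\sum_{k=1}^N\frac{\pi_k}{1-g_k\omega},\qquad\Psi=\frac\sigma{\bar g}\big(\sigma^2(\omega-\log w)+\log Q(w)\big).
\]
Using $\sum g_k=M$, we find
\begin{equation}\label{eq:der}
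J=\frac{\dd\log Q}{\dd\zeta}=-\sigma\omega P,\qquad\frac{\dd\Psi}{\dd\zeta}=-\frac{\sigma^2\omega^2}{\bar g}\sum_{k=1}^N\frac{\pi_kg_k}{1-g_k\omega}.
\end{equation}
Hence, for $|\zeta|\le c/\e$,
\begin{equation}\label{eq:taylor}
\log Q=-\tfrac12\zeta^2(1+O(\e\zeta)),\qquad\Psi=-\tfrac13\zeta^3(1+O(\e\zeta)).
\end{equation}

\begin{lm}\label{lm:curve}
Let $2^{-m-1}\le|Q(w)|\le3/4$, and let $\pm$ be the sign of $\Re\zeta$. Then
\begin{enumerate}[(a)]
\item $\pm\Re\Psi\ge c|\zeta|\min(|\zeta|,1/\e)^2-C$;
\item $q_I:=\sum_{k\in I}(g_k\log|w|+\log|1-g_k\omega|)\le C+C\e|\Re\Psi|$ for every $I\subset\{1,\dots,N\}$.
\end{enumerate}
\end{lm}

\begin{proof}
By symmetry and continuity, assume $\Im w>0$. Let $\kappa_i=\sum_k\pi_kg_k^i|1-g_k\omega|^{-2}$ for $i=0,1$. Then $\Im(\omega P)=\kappa_0\Im\omega$ and $\Im P=\kappa_1\Im\omega$. Parametrize the level curve of $|Q|$ through $w$ by $-\arg Q$, and put $\Xi=\sigma^2\Re(\omega-\log w)$. By \eqref{eq:der},
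\[
\dot\zeta=\frac\ii{\sigma\omega P},\qquad\Re\dot\zeta=\frac{\kappa_0\Im\omega}{\sigma|\omega P|^2}>0,\qquad\frac{\bar g}\sigma\Re\dot\Psi=\dot\Xi=\frac{\kappa_1\Im\omega}{|P|^2}>0.
\]
So the curve is an arc with two real ends, and it does not meet the unit circle. Let $w_0=e^{\zeta_0/\sigma}$ be the end with smaller $|\Re\zeta|$.

If $|w|>1$, then $w_0>1$, because $|Q|\ge1$ on $(-\infty,-1]$. If $|w|<1$, note that $|Q|$ is monotone on $(-1,0)$ and on $(0,1)$, and that $|Q(-x)|>Q(x)$ for $0<x<1$. So in that case $w_0\in(0,1)$, and $|\zeta_0|\le C$ by \eqref{eq:taylor}.

(a) The bound holds at $w_0$. For $|\zeta_0|\le C$ this follows from \eqref{eq:taylor}. For larger $\zeta_0$, the inequality $\Xi\ge\zeta_0^2/2$ gives $\Re\Psi\ge\zeta_0^2/(4\e)$.

Let $\eta=1+\e\sigma|\omega|$, so that $\kappa_1\ge\bar g/\eta^2$. Separating the terms with $g_k|\omega|\le1/2$, we get $|P|^2\le\kappa_0\le4+2|\omega|\kappa_1\le5\eta^2\kappa_1/\bar g$. Therefore
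\[
\Re\dot\Psi\ge\frac{\sigma^2|\omega|^2}{5\eta^2}\max\Big(\Re\dot\zeta,\ \frac{\Im\omega}{|\omega|}|\dot\zeta|\Big).
\]
The function $x=\max(|\Re\zeta|,\min(\Im\zeta,\pi\sigma/2))$ is comparable to $|\zeta|$. We have $\sigma|\omega|/\eta\ge c\min(x,1/\e)$. We also have $\Im\omega\ge c|\omega|$ when $|\Re\zeta|\le\Im\zeta\le\pi\sigma/2$. Hence $\Re\dot\Psi\ge c\min(x,1/\e)^2|\dot x|$, and integrating from $w_0$ proves (a).

(b) Let $P_I$ be the part of $P$ with $k\in I$. Then $\dot q_I=\Im(P_I\bar P)/|P|^2$, and
\[
\Im(P_I\bar P)=\Im\omega\sum_{i\in I,\,k\notin I}\frac{\pi_i\pi_k(g_i-g_k)}{|1-g_i\omega|^2|1-g_k\omega|^2}.
\]
So $|\dot q_I|\le\kappa_0\dot\Xi$. Outside the cone $|\arg\omega|\le\pi/8$ we have $\kappa_0\le7$. If $|w|<1$, the arc avoids the cone and $q_I(w_0)\le0$. Hence $q_I(w)\le7|\Xi(w)-\Xi(w_0)|$.

Inside the cone, the formula $\omega-\log w=\int_0^1\omega^2u(1+u\omega)^{-1}\dd u$ gives $\Xi\ge c\sigma^2\min(|\omega|^2,|\omega|)$. There the $k$th term of $q_I$ is at most
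\[
g_k\Re\omega+\log|1-g_k\omega|\le\min(g_k^2|\omega|^2,2g_k|\omega|),
\]
so $q_I\le C\Xi$. If $|w|>1$, the arc starts in the cone. Integrating from its last point in the cone before $w$ gives $q_I(w)\le C\Xi(w)$. In both cases (b) follows from $|\Xi|\le\e|\Re\Psi|+C$.
\end{proof}

Multiplying $f_r$ by a constant conjugates $\Gamma\Pi$. We multiply it by $Z_r^{n}$, with an integer $n$ for which $n_r:=\Delta_r\sigma/\bar g-n$ lies in $[-2,2]$. At the roots of $Q=Z_r$ we then have
\begin{equation}\label{eq:f}
f_r=\exp\big(\Delta_r\Psi-n_r\log Q+O(\e|\zeta|)\big).
\end{equation}
Next, $\phi_w/e_w$ is $\sigma$ times the following difference: the average of $\chi'$ over $[y-g_k/\sigma,y]$, minus $w$ times its average over $[y-g_k/\sigma,y+1/\sigma]$. A similar statement holds for $\psi_w$. Differentiating the averages with respect to the endpoint that differs, we get
\begin{equation}\label{eq:phi}
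\frac{\phi_w(k,l)}{e_w(k,l)}=-\frac{\chi''}2-\sigma\omega\chi'+O(\e+\e\sigma|\omega|),\qquad\psi_w(k,l)e_w(k+1,l)=\frac{\tilde\chi''}2-\sigma\omega\tilde\chi'+O(\e+\e\sigma|\omega|).
\end{equation}

By \eqref{eq:taylor}, on $|\zeta|\le c/\e$ there is a conformal coordinate $\xi=\zeta(1+O(\e\zeta))$ with $\log Q=-\xi^2/2$. Call a root \emph{near} if it lies in this disk and $|\xi|\le\e^{-1/10}$, and \emph{far} otherwise. The near roots correspond exactly to the solutions of $e^{-\xi^2/2}=z$ with $|\xi|\le\e^{-1/10}$.

\begin{lm}\label{lm:far}
The terms of $\Pi$ given by far roots sum to an operator of trace norm at most $C\e$.
\end{lm}

\begin{proof}
At a root of $Q=z$ we have
\[
|e_w(k,l)|=e^{y(k,l)\Re\zeta+q_{\{1,\dots,k-1\}}},\qquad|z/e_w(k+1,l)|=e^{-y(k+1,l)\Re\zeta+q_{\{k+1,\dots,N\}}},
\]
and $\sigma|\omega|\le e^{2|\zeta|}$. By \eqref{eq:phi} and Lemma \ref{lm:curve}(b), $\|\phi_w\|\,\|\psi_w\|\le Ce^{C|\zeta|+C\e|\Re\Psi|}$. By \eqref{eq:f} and Lemma \ref{lm:curve}(a), the term of $\Pi$ given by $w$ has trace norm at most $Ce^{-10|\zeta|}/|J|$.

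Right roots can collide, so $J$ may be small. We avoid this by averaging over $z$. Let $z$ vary in a disk of radius $c$ about $Z_r$, and continue the near roots analytically. The sum over the remaining left or right roots is a sum of residues at zeros of $Q-z$, so it is analytic in $z$. Its norm at the center is at most its mean over the disk. Since $\dd^2z=|zJ|^2\dd^2\zeta$, this mean is at most
\[
C\int_{|\zeta|\ge\e^{-1/10}/2,\ |\Im\zeta|\le\pi\sigma}e^{-10|\zeta|}|J|\,\dd^2\zeta.
\]
Let $\zeta_k=\sigma\log p_k$. If $g_k|\omega|\le1/2$, then $|1-g_k\omega|\ge1/2$. Otherwise
\[
|1-g_k\omega|=(1+g_k)|1-e^{(\zeta-\zeta_k)/\sigma}|\ge c\min(1,|\zeta-\zeta_k|)/(\sigma|\omega|).
\]
Hence $|J|\le Ce^{4|\zeta|}\sum_k\pi_k(1+|\zeta-\zeta_k|^{-1})$, and the integral is $O(\e)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}

\subsection{The Brownian formula}

A \emph{datum} $\mathfrak d$ consists of the following:
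\begin{itemize}
\item a $1$-periodic profile $\hat\h$, finite at finitely many points per period, with $|\max\hat\h|\le A-3$;
\item points $(\hat\alpha_j,\hat y_j)$ with $|\hat\alpha_j|\le2$, $|\hat y_j|\le A-3$ and $\hat\alpha_m=0$;
\item numbers $n_1,\dots,n_R\in[-2,2]$.
\end{itemize}
Define $\mathfrak F(\mathfrak d)$ by the integral in Theorem \ref{thm:finite}, with the following replacements.

The strip becomes $(0,1)\times\R$ with Lebesgue measure, and $y(k,S_k)$ becomes a standard Brownian motion $\B(\alpha)$. The weight $\hat\cV_0$ is the indicator that $\B+\hat\h<0$ on the time interval in question. The weight $\hat\cV_r$ has a factor $\theta_j$, for $j$ in block $r$, at each time in $\hat\alpha_j+\Z$ at which $\B<\hat y_j$. The exponents in $\Theta_r$ become $\lceil\hat\alpha_j-\alpha\rceil$, and $\sum_{k'}\pi_{k'}$ becomes $\int\dd\alpha'$. In \eqref{eq:Y}, the sum becomes $(2\pi n)^{-1/2}\int\E[\,\cdot\mid\B(0)=\B(n)=y]\,\dd y$.

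The left and right roots become the solutions of $e^{-\xi^2/2}=Z_r$ in the left and right half-planes, and
\[
\hat J=-\xi,\quad\hat f_r=e^{-\Delta_r\xi^3/3+n_r\xi^2/2},\quad\hat\phi_\xi=e^{\xi y-\alpha\xi^2/2}\big(-\tfrac12\chi''-\xi\chi'\big),\quad\hat\psi_\xi=e^{-\xi y+\alpha\xi^2/2}\big(\tfrac12\tilde\chi''-\xi\tilde\chi'\big).
\]
The $r$th factor of the product in \eqref{eq:C} becomes $\exp(-\Delta_r\mathrm{Li}_{5/2}(Z_r)/\sqrt{2\pi})$.

The coefficients in $\hat\Pi$ are $O(e^{-c|\xi|^3})$, the functions $\hat\phi_\xi,\hat\psi_\xi$ are $O(e^{C|\xi|})$, and $|\hat Y_{r,n}|\le Cn2^{-n}$. So $\mathfrak F$ is well defined. By dominated convergence it is continuous in the finitely many coordinates of $\mathfrak d$.

We will use a Fourier bound. Consider an increment of $y(k,S_k)$ of variance $v\ge1/3$. For $|\vartheta|\le\pi\sigma$, concavity of the logarithm shows that its characteristic function has modulus
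\begin{equation}\label{eq:cf}
\prod_k\big(1+g_k(1+g_k)|e^{\ii\vartheta/\sigma}-1|^2\big)^{-1/2}\le(1+c\e^2\vartheta^2)^{-v/(2\e^2)}\le C(1+|\vartheta|)^{-20}.
\end{equation}
For $|\vartheta|\le c/\e$, its logarithm is $-\frac12v\vartheta^2(1+O(\e\vartheta))$. Fourier inversion gives, uniformly over lattice points $x$,
\begin{equation}\label{eq:llt}
\sigma\,\prob(\text{increment}=x)=(2\pi v)^{-1/2}e^{-x^2/2v}+O(\e).
\end{equation}

We call a system and a datum with the same $n_r$ \emph{$\delta$-close} if
\begin{equation}\label{eq:close}
|Y_{r,n}-\hat Y_{r,n}|\le Cn^C2^{-n}\delta,\qquad\big|\langle\psi_w,\Gamma_r\phi_{w'}\rangle-\langle\hat\psi_\xi,\hat\Gamma_r\hat\phi_{\xi'}\rangle\big|\le Ce^{C|\xi|+C|\xi'|}\delta
\end{equation}
for all $r,n$ and all the functions $\psi_w,\phi_{w'}$ in \eqref{eq:Pi} that lie in copy $r$ and come from near roots.

\begin{lm}\label{lm:stable}
If a system is $\delta$-close to $\mathfrak d$ and $\e\le\delta\le1$, then the probability in Theorem \ref{thm:finite} is $\mathfrak F(\mathfrak d)+O(\delta)$. Likewise, if two data with the same $n_r$ satisfy \eqref{eq:close}, their values of $\mathfrak F$ differ by $O(\delta)$.
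\end{lm}

\begin{proof}
On the unit circle, $\oint\log(1-z/Q)\,\dd\log Q=0$, as one sees by expanding in $z$. So the exponent in \eqref{eq:WH} for $f_r$ equals
\[
\int_{-\ii\pi\sigma}^{\ii\pi\sigma}\Big(\Delta_r\frac{\dd\Psi}{\dd\zeta}+O(\e)\Big)\log\Big(1-\frac{Z_r}Q\Big)\frac{\dd\zeta}{2\pi\ii}.
\]
Here $|1-g_k\omega|\ge1$, so $\dd\Psi/\dd\zeta=-\zeta^2+O(\e|\zeta|^3)$ on the whole contour. By \eqref{eq:taylor} and \eqref{eq:cf}, the integral is
\[
\frac{\Delta_r}{2\pi}\int_\R\vartheta^2\log(1-Z_re^{-\vartheta^2/2})\,\dd\vartheta+O(\e)=-\frac{\Delta_r\mathrm{Li}_{5/2}(Z_r)}{\sqrt{2\pi}}+O(\e).
\]
Together with \eqref{eq:close}, this gives $\mathscr C=\hat{\mathscr C}+O(\delta)$.

Fredholm determinants are Lipschitz on sets that are bounded in trace norm. By Lemma \ref{lm:far}, we may drop the far roots from both determinants at cost $O(\e)$. For a near root, the coefficient $c_w$ in \eqref{eq:Pi} equals $\hat c_\xi(1+O(\e|\xi|^4))$, by \eqref{eq:der}--\eqref{eq:f}. What remains is the determinant of the identity plus the matrix with entries $c_w^{1/2}\langle\psi_w,\Gamma\phi_{w'}\rangle c_{w'}^{1/2}$. Since $\hat c_\xi=O(e^{-c|\xi|^3})$, the absolute values of these entries have bounded sum. By \eqref{eq:close}, their distances from the Brownian entries sum to $O(\delta)$. The case of two data is the same.
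\end{proof}

\subsection{Coupling with Brownian motion}

We use two results on independent centered variables $X_i$ with $\Sigma^2=\sum\E X_i^2$. In both, the $X_i'$ are independent centered Gaussian variables with the same variances, and the constants are absolute.
\begin{itemize}
\item (Sakhanenko \cite{Sak}) If $a\E|X_i|^3e^{a|X_i|}\le\E X_i^2$ for all $i$, then there is a coupling with $\E\exp(ca\max_n|\sum_{i\le n}(X_i-X_i')|)\le1+a\Sigma$.
\item (Rio \cite{Rio}; see also \cite{Bob}) There is a coupling with $\E(\sum X_i-\sum X_i')^2\le C\Sigma^{-2}\sum\E X_i^4$.
\end{itemize}

\begin{lm}\label{lm:couple}
Suppose that the finite points of $\hat\h$ and the points $(\hat\alpha_j,\hat y_j)$ are obtained from those of $\h$ and from $(\alpha_{k_j},y_j)$ by moves of $O(\e^2)$ horizontally and $O(\e)$ vertically. Suppose also that the $n_r$ agree. Then the system and the datum are $\delta$-close, with $\delta=\e\min\{\nu,\log(1/\e)\}$.
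\end{lm}

\begin{proof}
Each nontrivial factor of $\cV_r$ compares the path with a level at one time. We call such a factor an \emph{obstacle}. For $r=0$, the condition $S_{k+1}<\lambda_k$ for a blocked particle follows from the next such condition, because $S$ is nondecreasing. In \eqref{eq:close} the paths are either closed or end with $S_{k'+1}<\lambda_{k'}$. So only the obstacles of free particles matter, and they lie within $(\e^2,\e)$ of the points $(\alpha_k,-\h(\alpha_k))$.

Consider a stretch of at most $n$ periods. Let $\Upsilon$ be the maximum of $|y(i,S_i)-\B(\alpha)|$ over its obstacles and endpoints $i$, and over $|\alpha-\alpha_i|\le C\e^2$. There is a coupling with
\begin{equation}\label{eq:couple}
\E\Upsilon^2\le Cn^2\delta^2.
\end{equation}
Indeed, summing the geometric series gives, for $j=3,4$,
\[
\E|G_k-g_k|^je^{|G_k-g_k|/(2\e\sigma)}\le C(\e\sigma)^{j-2}g_k(1+g_k).
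\]
So Sakhanenko's theorem applies with $a=c/(\e\sigma)$. With the Brownian modulus of continuity, it gives \eqref{eq:couple} for $\delta=\e\log(1/\e)$. Rio's theorem, applied to each of the $O(n\nu)$ increments between consecutive obstacles, gives \eqref{eq:couple} for $\delta=\e\nu$.

\medskip
\emph{The operators.} The pairing in \eqref{eq:close} is
\[
\sum_{k=1}^N\sum_{k'\ge k}\pi_k\pi_{k'}\cdot\frac1\sigma\sum_l\frac{\psi_w}{\Theta_r}(k,l)\,\E_{k,l}\big[\cV_r(k,k')(\Theta_r\phi_{w'})(k',S_{k'+1})\big].
\]
Match $(k,k')$ with the times $\alpha\in[\alpha_k,\alpha_{k+1})$ and $\alpha'\in[\alpha_{k'},\alpha_{k'+1})$ in the Brownian integral, and let $n-1\le\alpha'<n$. We omit the factor $C2^{-n}e^{C|\xi|+C|\xi'|}$ from all bounds.

At cost $O(\e^2)$, discard the terms with $k=k'$ and the times within $C\e^2$ of some $\hat\alpha_j+\Z$. For the remaining terms, the factors $\Theta_r$ agree. By \eqref{eq:phi} and Taylor expansion of $e_w$, the functions $\phi,\psi$ are within $O(\e)$ of the compactly supported Lipschitz functions $\hat\phi,\hat\psi$.

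For $r\ge1$ the two paths meet the same obstacles. For $r=0$ the lists can differ within time $C\e^2$ of an endpoint. Both endpoints lie at least $2$ below all obstacles, so these extra obstacles have no effect unless $\Upsilon\ge c$. In every case, the relevant starting heights at which $\cV_r\ne\hat\cV_r$ are covered by $O(n)$ intervals of length $O(\Upsilon+\e)$. By \eqref{eq:couple}, matched terms differ by $O(n^2\delta)$. Summing over $n$ proves the second bound in \eqref{eq:close}.

\medskip
\emph{The loops.} Sum over $l$ in \eqref{eq:Y} first. Up to $O(n2^{-n}\e)$, we get
\[
Y_{r,n}=\sigma\E_{1,0}[F;\ S_{nN+1}=nM],
\]
where $F$ is the corresponding integral over the starting height, taken with the levels of the datum. It is a function of the heights of the path at the obstacles. It is $Cn2^{-n}$-Lipschitz in the supremum norm, and $F(0)=O(2^{-n})$. In $\hat Y_{r,n}$ we may move the obstacles to the discrete times at cost $O(n^C2^{-n}\delta)$, by the modulus of continuity of the periodically extended bridge.

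Cut the rescaled walk into two pieces $X_1,X_2$, each of variance at least $1/3$ and each started from $0$. Let $x_i$ be the endpoint of $X_i$, and let $X_i^x$ be $X_i$ conditioned on $x_i=x$. Independent geometric variables conditioned on their sum increase stochastically with the sum. This is Efron's property \cite{Ef}. It holds here because the conditional law is the invariant law of an attractive zero-range process on a cycle with rates $p_k$. So there is a coupling with $\|X_i^x-X_i^{x'}\|_\infty\le|x-x'|$. We extend it to all real $x$ by linear interpolation, and as a constant below the smallest value. Comparison with $X_i$ gives $\E\|X_i^x\|_\infty\le|x|+C\sqrt n$.

The Brownian pieces $\B_i$ have the same properties. Let $\mathfrak p_i$ be the densities of their endpoints. In the following chain, $\approx$ means equality up to $O(n^C2^{-n}\delta)$:
\begin{align*}
Y_{r,n}&\approx\E\big[\mathfrak p_2(-x_1)F(X_1,X_2^{-x_1})\big]\approx\int\mathfrak p_1(-x)\mathfrak p_2(x)\,\E F(\B_1^{-x},X_2^x)\,\dd x\\
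&\approx\E\big[\mathfrak p_1(-x_2)F(\B_1^{-x_2},X_2)\big]\approx\hat Y_{r,n}.
\end{align*}
The first step uses \eqref{eq:llt}. The third uses a Riemann sum and \eqref{eq:llt}. The second and fourth replace the unconditioned piece of the walk by a Brownian one, using \eqref{eq:couple} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Completion of the proof}

\begin{lm}\label{lm:ident}
Let $\mathfrak d$ be a datum with $|\hat\alpha_j|\le1$ and $|\hat y_j|,|\max\hat\h|\le A-5$, in which $\hat y_j$ is nonincreasing in each block. Suppose that $n_r$ is the fractional part of $x\Delta_r$ for some $x>0$ and all $r$. Then
\[
\mathfrak F(\mathfrak d)=\F_{\hat\h}\big((-\hat y_j)_j;(\hat\alpha_j+x\tau_j,\tau_j)_j\big).
\]
\end{lm}

\begin{proof}
Both sides are continuous, so we may assume that the $\hat y_j$ are distinct. Consider systems with equal rates and $L=2N$, for which $\sigma/\bar g=\sqrt{2N}$. Give them one free particle for each finite point of $\hat\h$, in such a way that the points \eqref{eq:h} converge to those of $\hat\h$. The interpolated profiles then converge to $\hat\h$. By (F1), the right side is the limit of the corresponding probabilities.

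The gaps of the sequence $\sqrt{2N}$ tend to zero. By Dirichlet's approximation theorem, there is a subsequence along which $\tau_j(\sqrt{2N}-x)\to0$ modulo $1$ for all $j$. Along it, the numbers $n_r$ of the systems can be chosen to converge to those of $\mathfrak d$, and $\alpha_{k_j}\to\hat\alpha_j$ modulo $1$. Translate each point $(k_j,a_j)$ by a multiple of $(N,M)$, and shift the labels by $o(N)$ so that $k_m=1$, keeping all heights unchanged. The systems' own data $(\h,\alpha_{k_j},y_j,n_r)$ then converge to $\mathfrak d$. By Lemmas \ref{lm:stable} and \ref{lm:couple} and the continuity of $\mathfrak F$, the probabilities also converge to $\mathfrak F(\mathfrak d)$.
\end{proof}

We now prove Theorem \ref{thm:main}. We may assume that $\e$ is small. The event $\{H(\gamma_j,\tau_j)\le\beta_j\}$ equals $\{\lambda_{k_j}(t_j)\ge a_j+\lfloor t_j\rfloor\}$, where $|y_j+\beta_j|\le2\e$. By (F2) we may reorder, relabel and translate so that \eqref{eq:order} holds, $1\le k_j\le N$, and $|\max\h|\le1$. Take $A=b+8$.

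Let $\gamma_*=\gamma_m-\tau_m\sigma/\bar g$, which lies in $[0,\e^2]$. Let $\mathfrak d_\pm$ be the data with
\[
\hat\h=\h(\cdot+\gamma_*),\qquad\hat\alpha_j=\gamma_j-\tau_j\sigma/\bar g-\gamma_*,\qquad\hat y_j=y_j\pm2\e,
\]
and with $n_r$ the fractional part of $\Delta_r\sigma/\bar g$. By Lemmas \ref{lm:stable} and \ref{lm:couple}, the probability in \eqref{eq:main} is within $C\e\min\{\nu,\log(1/\e)\}$ of both $\mathfrak F(\mathfrak d_+)$ and $\mathfrak F(\mathfrak d_-)$. By Lemma \ref{lm:ident} and (F2), the value of $\F_\h$ in \eqref{eq:main} lies between these two numbers. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:pfsharp}

By (F2), the one-point laws of the fixed point at $\tau=1$, started from a single point of height $0$ per period, are continuous and are tight uniformly in $\gamma$. Fix $b$ so that each gives mass at least $1/2$ to $[-b+2,b-2]$. The variable $H$ takes values in a lattice of spacing $1/\sigma$. So for a step initial condition its distribution function is constant on an interval over which $\F_\h$ increases by at least $c/\sigma$. Therefore
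\begin{equation}\label{eq:lattice}
\mathrm{Err}(1,b)\ge c/\sigma.
\end{equation}
In part (ii) we have $\e=2/\sigma$, so this proves its first claim.

\subsection{Proof of (i)}

Suppose that $\e\ge c$ along a subsequence. By \eqref{eq:lattice}, $\sigma\to\infty$. So the slowest particle $k$ has $g_k\ge c\sigma$. Then $\bar g\ge g_k^3/\sigma^2\ge c\sigma$, and the time in \eqref{eq:H} satisfies $t\le C\tau\sigma^2$. Here and below $C$ does not depend on $\tau$.

Take the step initial condition in which $k$ is free, and take $\gamma=\alpha_k+\tau\sigma/\bar g$. Particle $k$ makes at most $\mathcal N$ jumps by time $t$, where $\mathcal N$ is Poisson with mean $t+t/g_k$. Hence $H(\gamma,\tau)-\max\h\ge(t-\mathcal N)/\sigma$. For $\tau\le1$ the right side has second moment at most $C\tau$, so
\[
\prob\big(H(\gamma,\tau)\le\max\h-\tau^{1/3}\big)\le C\tau^{1/3}.
\]
By (F2), the corresponding value of $\F_\h$ is at least $\F_0(-\tau^{1/3};(0,\tau))$. By (F3), this has a positive limit as $\tau\to0$. For a small fixed $\tau$, this contradicts $\mathrm{Err}(\tau,1)\to0$.

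\subsection{A self-similar profile}

Now let $g_k\equiv1$. Let $\bar S$ be the walk from $0$ with steps $G_k-1$, which have variance $2$ and third cumulant $6$. Let $\bar\B=\sqrt2\,\B$. Fix a large perfect square $K$. Set $\mathcal C_0=\{(0,0)\}$ and $\ell_0=0$, and with $n=K^{j+1}$ define
\[
\mathcal C_{j+1}=\mathcal C_j\cup\big(\mathcal C_j+(\ell_j+n,\sqrt n)\big),\qquad\ell_{j+1}=2\ell_j+n.
\]
Then $\mathcal C_j\subset[0,2K^j]\times[0,2K^{j/2}]$. Put $X_j=\max_{(i,h)\in\mathcal C_j}(\bar S_i+h)$ and $\tilde X_j=X_j-\bar S_{\ell_j}$. A superscript $\B$ denotes the same quantities for $\bar\B$.

\begin{lm}\label{lm:cantor}
If $K$ is large enough, then $\E X_j^\B-\E X_j\ge cj$ for all $j$.
\end{lm}

\begin{proof}
We argue as in the contraction method with Zolotarev metrics \cite{NR}. In this proof, $C$ does not depend on $K$ or $j$. For independent copies $(X,\tilde X)$ and $(X',\tilde X')$ of $(X_j,\tilde X_j)$, and an independent $\bar S_n$,
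\begin{equation}\label{eq:rec}
(X_{j+1},\tilde X_{j+1})\overset{d}=(X+W^+,\ \tilde X'+W^-+\sqrt n),\qquad W=\bar S_n+\sqrt n+X'-\tilde X.
\end{equation}
Since $\E X=\E\tilde X$, centering the copies does not change $W$. It suffices to show that $d_j:=\E(W^\B)^+-\E W^+\ge c$.

Let $\mathbf X_j$ be the vector $K^{-j/2}(X_j,\tilde X_j)$ minus its mean. Define
\[
\rho_j=K^{j/2}\sup\big|\E F(\mathbf X_j)-\E F(\mathbf X_j^\B)\big|,
\]
where the supremum is over $F\in C^2(\R^2)$ with $\|D^2F(v)\|\le e^{|v|}$. We may assume $F(0)=0$ and $DF(0)=0$. Note that $\rho_0=0$.

Expanding the characteristic function to third order gives, uniformly in $u$,
\[
\E(\bar\B_n+u)^+-\E(\bar S_n+u)^+=\frac1\pi\int_0^\infty\Re\big[(\E e^{\ii\vartheta\bar S_n}-e^{-n\vartheta^2})e^{\ii\vartheta u}\big]\frac{\dd\vartheta}{\vartheta^2}=\frac{ue^{-u^2/4n}}{4\sqrt{\pi n}}+O(n^{-1/2}).
\]
Apply this at $u=\sqrt n+X'-\tilde X$, using $\E|X'-\tilde X|\le CK^{j/2}$. Then replace the two copies by Brownian ones, using that $u\mapsto\E(\bar\B_n+u)^+$ has second derivative at most $Cn^{-1/2}$. With $c_1=e^{-1/4}/(4\sqrt\pi)$, we obtain
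\begin{equation}\label{eq:dj}
|d_j-c_1|\le CK^{-1/2}(1+\rho_j).
\end{equation}

To bound $\rho_{j+1}$, first replace $\bar S_n$ by $\bar\B_n$ in \eqref{eq:rec}, and replace the centering constants of $W^\pm$ by the Brownian ones. For large $K$, the variables involved, divided by $\sqrt n$, have uniformly bounded exponential moments of the required order. By Rio's theorem and the Cauchy--Schwarz inequality, these replacements change $\E F$ by at most $C(1+|d_j|)/\sqrt n$.

Now integrate out $\bar\B_n$, using $W$ as the variable of integration. The result is a $C^2$ function of the two copies of $\mathbf X_j/\sqrt K$, whose Hessian at $v$ is at most $Ce^{C|v|}$. As a function of either copy of $\mathbf X_j$, averaged over the other, it has Hessian at most $CK^{-1}e^{|v|}$ for large $K$. Replacing the copies one at a time gives
\[
\rho_{j+1}\le C(1+|d_j|)+CK^{-1/2}\rho_j.
\]
For large $K$, this and \eqref{eq:dj} show by induction that $\rho_j$ is bounded by an absolute constant and that $d_j\ge c_1/2$.
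\end{proof}

\subsection{Proof of (ii)}

Let $j$ be the largest integer with $K^j\le\sigma$, so that $j\asymp\log(1/\e)$. For $(i,h)\in\mathcal C_j$, let particle $k=\lfloor N/2\rfloor+i$ be free with $\lambda_k=\mu_k-h$, and let all other particles of the period be blocked. This is a valid initial condition, because $i-h$ increases strictly along $\mathcal C_j$ and $\ell_j<M$. We observe particle $1$ at $\tau=1$.

All obstacles of $V_0$ lie in one window per period, of duration $\ell_j/N=O(\e)$. A walk that enters the window at height $y$ survives if and only if $y+(X_j+1)/\sigma<0$, and it leaves at height $y+\bar S_{\ell_j}/\sigma$. We claim that replacing $X_j$ by $\E X_j$ in the survival condition changes the quantities in \eqref{eq:close} by no more than the bounds there with $\delta=\e$.

Paths that start or end in a window contribute $O(\e)$. For the other paths, make the replacement in one window at a time. Each difference has the form
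\[
\frac1\sigma\sum_y\E\Big[\big(\mathbf 1_{\sigma y+X_j+1<0}-\mathbf 1_{\sigma y+\E X_j+1<0}\big)\,\mathcal K\big(y,y+\bar S_{\ell_j}/\sigma\big)\Big],
\]
where $\mathcal K$ accounts for the rest of the path. On each side of the window, the path either reaches a test function without meeting an obstacle, or it runs freely for time at least $1/2$. We apply \eqref{eq:phi} in the first case and \eqref{eq:llt} in the second. All remaining transition kernels have row and column sums at most one. Hence, apart from the factors in \eqref{eq:close},
\[
\mathcal K(y,y')=\mathcal K_0+O(|y|+|y'|+\e)
\]
with a bounded constant $\mathcal K_0$. The constant contributes $O(1/\sigma)$, because $X_j-\E X_j$ has mean zero. The rest contributes $O(\e+\E(X_j^2+\bar S_{\ell_j}^2)/\sigma^2)=O(\e)$. This proves the claim. The same argument applies to Brownian motion.

After the replacement there is one obstacle per period. Let $F_*$ be the one-point distribution function of the fixed point, at the observed location, started from a single point of height $0$ at $\alpha_{\lfloor N/2\rfloor}$. Lemma \ref{lm:couple} with $\nu=1$ and Lemmas \ref{lm:stable} and \ref{lm:ident} give, for $|\beta|\le b-1$,
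\[
\prob(H\le\beta)=F_*(\beta-\E X_j/\sigma)+O(\e),\qquad\F_\h(\beta)=F_*(\beta-\E X_j^\B/\sigma)+O(\e).
\]
Both shifts and $\max\h$ tend to zero. Integrating the difference over $|\beta|\le b-1$, and using the choice of $b$ and Lemma \ref{lm:cantor}, we obtain for large $N$
\[
2b\,\mathrm{Err}(1,b)\ge\frac{\E X_j^\B-\E X_j}{2\sigma}-C\e\ge c\e\log(1/\e).
\]
This completes the proof of Theorem \ref{thm:sharp}. \qed

\begin{thebibliography}{99}
\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.
\bibitem{BLL} J. Baik, Y. Liao and Z. Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964.
\bibitem{BL18} J. Baik and Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{BL19} J. Baik and Z. Liu. Multipoint distribution of periodic TASEP. \emph{J. Amer. Math. Soc.} 32 (2019).
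\bibitem{BL21} J. Baik and Z. Liu. Periodic TASEP with general initial conditions. \emph{Probab. Theory Related Fields} 179 (2021). arXiv:1912.10143.
\bibitem{BLS} J. Baik, Z. Liu and G. L. F. Silva. Limiting one-point distribution of periodic TASEP. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).
\bibitem{Bob} S. G. Bobkov. Entropic approach to E. Rio's central limit theorem for $W_2$ transport distance. \emph{Statist. Probab. Lett.} 83 (2013).
\bibitem{Ef} B. Efron. Increasing properties of P\'olya frequency functions. \emph{Ann. Math. Statist.} 36 (1965).
\bibitem{Ev} M. R. Evans. Bose--Einstein condensation in disordered exclusion models and relation to traffic flow. \emph{Europhys. Lett.} 36 (1996).
\bibitem{Kac} M. Kac. Toeplitz matrices, translation kernels and a related problem in probability theory. \emph{Duke Math. J.} 21 (1954).
\bibitem{KF} J. Krug and P. A. Ferrari. Phase transitions in driven diffusive systems with random rates. \emph{J. Phys. A} 29 (1996).
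\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{MR} K. Matetski and D. Remenik. KPZ fluctuations of periodic TASEP. arXiv:2612.51153.
\bibitem{NR} R. Neininger and L. R\"uschendorf. A general limit theorem for recursive algorithms and combinatorial structures. \emph{Ann. Appl. Probab.} 14 (2004).
\bibitem{PP} V. S. Poghosyan and V. B. Priezzhev. Determinant solution for the TASEP with particle-dependent hopping probabilities on a ring. arXiv:cond-mat/0607751.
\bibitem{Pro} S. Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. \emph{Phys. Rev. Lett.} 116 (2016).
\bibitem{RS} A. R\'akos and G. M. Sch\"utz. Bethe ansatz and current distribution for the TASEP with particle-dependent hopping rates. \emph{Markov Process. Related Fields} 12 (2006).
\bibitem{Rio} E. Rio. Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009).
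\bibitem{Sak} A. I. Sakhanenko. Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed. \emph{Trudy Inst. Mat. (Novosibirsk)} 3 (1984).
\end{thebibliography}

\end{document}
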